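\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\G{\Gamma}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\calg{\mathcal G}
\def\calh{\mathcal H}
\def\calk{\mathcal K}
\def\caln{\mathcal N}
\def\calp{\mathcal P}
\def\cals{\mathcal S}
\def\uE{\underline{E}}
\DeclareMathOperator{\out}{Out}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\gl}{GL}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tw}{Tw}

\title[Proper actions of automorphism groups of RAAGs]{Minimal classifying spaces for proper actions of automorphism groups of right-angled Artin groups}
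\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every finite graph $\G$, the group $\out(A_\G)$ has a cocompact classifying space for proper actions whose dimension is its virtual cohomological dimension. The same holds for $\aut(A_\G)$ and for the relative automorphism groups of Day and Wade. In particular, these groups have finitely many conjugacy classes of finite subgroups.

The proof has two parts. We build such a space for every finite extension of a right-angled Artin group, and we replace the subnormal series of Day and Wade by a series that is normal in the whole group.
\end{abstract}

\maketitle

\section{Introduction}

A finite graph $\G$ defines a right-angled Artin group (RAAG) $A_\G$, with one generator for each vertex and one commutation relation for each edge. The groups $\out(A_\G)$ include $\gl(n,\Z)$ and $\out(\F_n)$. Each of these two acts on a complex that is as small as one could ask: the well-rounded retract \cite{Ash} and the spine of Outer space \cite{CuV,KV}. In both cases the action is proper and cocompact, every finite subgroup has a contractible fixed set, and the dimension is the virtual cohomological dimension (vcd). We show that a complex with these properties exists for every $\G$.

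A \emph{classifying space for proper actions} $\uE G$ is a $G$-CW complex with finite stabilizers in which the fixed set of each finite subgroup is contractible (so nonempty). We call a cocompact one a \emph{finite model} for $G$. If $G$ is virtually torsion-free, a finite model has dimension at least $\vcd(G)$.

Let $\calg$ and $\calh$ be sets of special subgroups of $A_\G$. The \emph{relative automorphism group} $\out(A_\G;\calg,\calh^t)$ consists of the outer automorphisms that preserve each member of $\calg$ and act trivially on each member of $\calh$, in both cases up to conjugacy. Day and Wade \cite{DW} proved that these groups are of type VF: some finite index subgroup has a finite classifying space. Our main result strengthens their theorem.

\begin{thmA}\label{A}
Let $\G$ be a finite graph and let $R$ be $\out(A_\G)$, $\aut(A_\G)$, or any relative automorphism group $\out(A_\G;\calg,\calh^t)$. Then $R$ has a cocompact classifying space for proper actions of dimension exactly $\vcd(R)$.
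\end{thmA}

\begin{corA}\label{B}
For $R$ as above:
\begin{enumerate}
\item $R$ has finitely many conjugacy classes of finite subgroups.
\item The normalizer and centralizer of each finite subgroup are of type VF.
\item Every torsion-free finite index subgroup of $R$ has a finite classifying space whose dimension is its cohomological dimension.
\end{enumerate}
\end{corA}

Theorem~\ref{A} is not a formal consequence of type VF. Leary and Nucinkis \cite{LN} found groups of type VF with infinitely many conjugacy classes of finite subgroups. Degrijse and Souto \cite{DS} found outer automorphism groups that have finite models, but none of dimension equal to the vcd.

Day, Sale and Wade \cite{DSW} gave an algorithm that computes $\vcd(\out(A_\G))$. Bregman, Charney and Vogtmann \cite{BCV1} built a contractible Outer space on which $\out(A_\G)$ acts properly, but in general not cocompactly. Earlier work on finite subgroups concerns \emph{untwisted} automorphisms. Finite untwisted groups were realized on cube complexes by Hensel and Kielak \cite{HK2} and, allowing graph symmetries, by Fioravanti \cite{Fi}. The closest result to Corollary~\ref{B} is in \cite{BCV2}: the pure untwisted group $U^0(A_\G)$ has finitely many conjugacy classes of finite subgroups. That paper leaves open both graph symmetries and twists. It also conjectures that the cocompact complex $K_\G$ of \cite{CSV} is a model for $\uE U^0(A_\G)$. The dimension of $K_\G$ can exceed the vcd \cite{Co}.

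\subsection{Finite extensions and normal series}

Theorem~\ref{A} rests on two further results. Let $d(\G)$ be the largest size of a clique in $\G$, which is the cohomological dimension of $A_\G$.

\begin{thmA}\label{C}
If $A_\G$ is a normal subgroup of finite index in a group $G$, then $G$ has a finite model of dimension $d(\G)$.
\end{thmA}

There is no hypothesis on how $G$ acts on $A_\G$. The idea is to split $A_\G$ over the smallest separating subgraphs that lie in the link of a vertex. Automorphisms permute the corresponding subgroups, even in the presence of twists, and minimality controls how the splittings cross. We then induct using a cube complex similar to Guirardel's core \cite{Gu}.

The series in \cite{DW} is built one restriction map at a time, so a finite subgroup need not normalize it. We restrict to all invariant subgroups of a given rank at once.

\begin{thmA}\label{D}
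The group $R=\out(A_\G;\calg,\calh^t)$ has a finite series of subgroups, all normal in $R$, in which each consecutive quotient is
\begin{itemize}
\item a finite group,
\item a RAAG, or
\item a finite direct product of groups $\gl(m,\Z)$ and Fouxe-Rabinovitch groups of free factor decompositions of special subgroups.
\end{itemize}
\end{thmA}

Theorem~\ref{C} is proved in Section~\ref{s:ext}. Section~\ref{s:res} studies the restriction maps, and Section~\ref{s:dec} proves Theorems~\ref{D} and~\ref{A}. The final dimension count follows the method of \cite{DSW}.

Our models are assembled by homotopy theory. We do not place them inside the Outer space of \cite{BCV1}, we do not settle the conjecture about $K_\G$, and we do not claim that the model in Theorem~\ref{C} is CAT(0). Nor do we treat peripheral subgroups that are not special; for untwisted automorphisms, see \cite{Ab}.

\section{Background}

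\subsection{Special subgroups and automorphisms}

Subgraphs are full and are identified with their vertex sets. We often write $\Delta$ for the special subgroup $A_\Delta$. The link $\lk(\Delta)$ is the set of vertices adjacent to every vertex of $\Delta$, with $\lk(\emptyset)=\G$, and $\st(\Delta)=\Delta\cup\lk(\Delta)$. Let $Z(\Delta)$ be the set of $v\in\Delta$ with $\Delta\subset\st(v)$. The center, centralizer and normalizer of $A_\Delta$ are the special subgroups on $Z(\Delta)$, $Z(\Delta)\cup\lk(\Delta)$ and $\st(\Delta)$ \cite[Proposition 2.1]{DW}.

Conjugates of special subgroups are \emph{parabolic}, and a finite intersection of parabolic subgroups is parabolic \cite{DKR}. If a conjugate of $A_\Lambda$ lies in $A_\Delta$, then abelianizing shows that $\Lambda\subset\Delta$. The retraction $A_\G\to A_\Delta$ shows that $A_\Delta$ does not properly contain a conjugate of itself. It also shows that conjugacy between subgroups of $A_\Delta$ can be realized inside $A_\Delta$.

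Write $v\le w$ if $\lk(v)\subset\st(w)$. The \emph{elementary} automorphisms are the inversions $v\mapsto v^{-1}$, the transvections $v\mapsto vw$ for distinct $v\le w$, and the extended partial conjugations $\pi^x_L$. Here $L$ is a union of components of $\G-\st(x)$, and $\pi^x_L$ conjugates $L$ by $x$. They generate a normal subgroup $\out^0(A_\G)$, and every outer automorphism is a graph symmetry times an element of $\out^0(A_\G)$ \cite{La}. A superscript $0$ on a relative group denotes its intersection with $\out^0(A_\G)$.

We use the following results, with the arXiv numbering of \cite{DW}.
\begin{enumerate}
\item[(R1)] The group $\out^0(A_\G;\calg,\calh^t)$ is generated by the elementary automorphisms in it. An elementary automorphism that preserves $A_\Delta$ restricts to a trivial or elementary element of $\out(A_\Delta)$ \cite[Theorem D and Section 2.5]{DW}.
\item[(R2)] The automorphism $\pi^x_L$ acts trivially on $\Delta$ if and only if $L\cap\Delta=\emptyset$ or $\Delta-\st(x)\subset L$. It preserves $\Delta$ whenever $x\in\Delta$ \cite[Lemma 2.2]{DW}.
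\item[(R3)] The group $\out^0(A_\G)$ preserves $\Delta$ if and only if $\Delta$ is upwards closed under $\le$ and meets at most one component of $\G-\st(x)$ for each $x\notin\Delta$. It preserves each set $\{w: v\le w\}$ \cite[Propositions 2.3 and 3.3]{DW}.
\item[(R4)] If $\out^0(A_\G;\calg)$ preserves $\Delta$ and $\Lambda$, it preserves $\Delta\cap\Lambda$. It preserves $\Delta\cup\Lambda$ if some $v\in\Delta\cap\Lambda$ has $\st(v)\subset\Delta\cup\Lambda$ \cite[Corollary 3.12 and Lemma 3.13]{DW}.
\item[(R5)] Let $\Delta\in\calg$ and $\caln\subset\calg$. Call two vertices \emph{$\caln$-adjacent} if they are adjacent or lie in a common member of $\caln$. If $T\subset\G-\Delta$ is connected under this relation, then $\out^0(A_\G;\calg)$ preserves the set of vertices of $\Delta$ that are $\caln$-adjacent to a vertex of $T$. In particular, it preserves $\lk(t)\cap\Delta$ for $t\notin\Delta$ \cite[Corollaries 3.15 and 3.16]{DW}.
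\item[(R6)] Suppose $\G$ is connected and $Z(\G)=\emptyset$. The elements of $\out^0(A_\G)$ that act trivially on every proper $\out^0(A_\G)$-invariant special subgroup form a finitely generated free abelian group. This follows from \cite[Theorem 4.1]{CV}, as shown in the proof of \cite[Proposition 5.4]{DW}.
\end{enumerate}

\begin{lemma}\label{l:sep}
Suppose that $\G-S$ is disconnected and that each vertex of $S$ has a neighbor in every component of $\G-S$. Then $\out^0(A_\G)$ preserves $S$, and it preserves $S\cup C$ for each component $C$ with at least two vertices.
\end{lemma}

\begin{proof}
We check (R3). If $u$ has a neighbor in a component $C$ and $u\le w$, then $w\in S\cup C$. This makes both kinds of subgraph upwards closed. If $x\notin S\cup C$, then $C$ misses $\st(x)$, so $(S\cup C)-\st(x)$ is connected. This gives the second condition for $S\cup C$, and also for $S$ on choosing $C$ with $x\notin C$.
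\end{proof}

The next lemma goes back to Laurence \cite{La}; see also \cite[Section 2]{Ab}.

\begin{lemma}\label{l:sigma}
Each $\Phi\in\out(A_\G;\calg)$ can be written as $\sigma\Phi_0$, where $\sigma$ is a graph symmetry stabilizing each member of $\calg$ and $\Phi_0\in\out^0(A_\G;\calg)$.
\end{lemma}

\begin{proof}
The matrix of $\Phi$ on $H_1(A_\G)$ has nonzero determinant. So there is a permutation $\sigma$ of the vertices such that $\sigma(v)$ has nonzero coefficient in $\Phi(v)$ for all $v$. It stabilizes each member of $\calg$. Write $\Phi=\tau\Phi_1$ with $\tau$ a graph symmetry and $\Phi_1\in\out^0(A_\G)$. By (R3), $v\le\tau^{-1}\sigma(v)$ for all $v$. As $\tau^{-1}\sigma$ has finite order, it preserves each equivalence class of $\le$. Such a permutation is a graph symmetry lying in $\out^0(A_\G)$, by the proof of \cite[Proposition 3.3]{DW}.
\end{proof}

\subsection{Finite models and free products}

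The following is a standard construction; compare \cite[Section 3]{Lu}.

\begin{lemma}\label{l:assemble}
Let $G$ act cocompactly on a polyhedral complex or $G$-CW complex $X$ such that $X^F$ is contractible for every finite $F\le G$. Suppose the stabilizer $G_c$ of each cell $c$ has a finite model of dimension at most $n-\dim c$. Then $G$ has a finite model of dimension at most $n$.
\end{lemma}

\begin{proof}
A finite model for a group is also one for its finite index subgroups. After barycentric subdivision we may therefore assume that $X$ is a $G$-CW complex. The space $X\times\uE G$ is a classifying space for proper actions. It is built by attaching one piece $(G\times_{G_c}\uE G)\times D^{\dim c}$ for each orbit of cells, along the boundary of the disc. As a $G_c$-space, $\uE G$ is homotopy equivalent to the given model for $G_c$. Substitute these models one at a time, making the attaching maps cellular. This does not change the $G$-homotopy type.
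\end{proof}

We also need the relative Karrass--Pietrowski--Solitar theorem.

\begin{theorem}[Hensel--Kielak {\cite[Section 4]{HK1}}]\label{t:HK}
Let $W=W_1*\dots*W_k*\F_m$ be finitely generated and torsion-free, with each $W_i$ nontrivial. Suppose that $W$ is normal of finite index in $\overline W$, and that $\overline W$ permutes the $W$-conjugacy classes of the $W_i$. Then $\overline W$ acts without inversions on a tree on which $W$ has trivial edge stabilizers, and whose nontrivial vertex stabilizers in $W$ are exactly the conjugates of the $W_i$.
\end{theorem}

In \cite{HK1} the group $\overline W$ lies in $\aut(W)$. If $k+m\ge2$, one reduces to that case by dividing out the centralizer of $W$, which is finite. If $k+m\le1$, take a point or a line.

\section{Finite extensions of right-angled Artin groups}\label{s:ext}

Let $A=A_\G$ be normal of finite index in $G$. Until the proof of Theorem~\ref{C}, assume that $\G$ is not complete.

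\subsection{Cuts and invariant trees}

Call $S\subset\G$ a \emph{cut} if $\G-S$ is disconnected and $\lk(S)\ne\emptyset$. We allow $S=\emptyset$. The link of any vertex outside $Z(\G)$ is a cut. Let $\cals$ be the set of cuts with the fewest vertices. Subsets of cuts have nonempty links, so
\begin{equation}\label{e:min}
\G-I\text{ is connected whenever } I\subsetneq S\in\cals .
\end{equation}
In particular, each $S\in\cals$ satisfies the hypothesis of Lemma~\ref{l:sep}. Call a component of $\G-S$ \emph{large} if it has at least two vertices. By Lemma~\ref{l:sep}, $G$ permutes the $A$-conjugacy classes of the groups $A_S$, so it acts on $\cals$. The stabilizer $G_S$ permutes the $A$-conjugacy classes of the groups $A_{S\cup C}$ with $C$ large.

\begin{proposition}\label{p:trees}
There are trees $T_S$, for $S\in\cals$, and an action of $G$ on $\bigsqcup T_S$ without inversions, covering the action on $\cals$, with the following properties.
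\begin{enumerate}
\item The action of $A$ on $T_S$ is minimal and cocompact.
\item Each edge stabilizer in $A$ is conjugate to $A_S$. Each vertex stabilizer in $A$ is conjugate to $A_S$ or to some $A_{S\cup C}$ with $C$ large.
\item Each $A_{S\cup C}$ with $C$ large fixes a vertex.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to build a $G_S$-tree for one $S$ in each orbit, and then induce. The construction is a blow-up of a tree of cylinders \cite{GL3}.

Write $A$ as a graph of groups with a central vertex $A_S$ and all edge groups equal to $A_S$. There is an edge to a vertex $A_{S\cup C}$ for each large $C$, and a loop for each one-vertex component. Let $T$ be the Bass--Serre tree, let $\Omega$ be the set of vertices lying over the $A_{S\cup C}$, and let $\calp$ be the set of conjugates of $A_S$. A vertex of $\Omega$ is the only point fixed by its stabilizer, so $G_S$ acts on $\Omega$ as well as on $\calp$.

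For $P\in\calp$, the fixed subtree $T^P$ is the union of the edges with stabilizer $P$. These subtrees cover $T$. Two of them meet in at most one point, and that point is in $\Omega$. So the bipartite graph $B$ on $\calp\sqcup\Omega$, in which $P$ is joined to the points of $\Omega_P=\Omega\cap T^P$, is a tree. The group $G_S$ acts on $B$.

Fix $P\in\calp$, and put $W=N_A(P)/P\cong A_{\lk(S)}$ and $\overline W=N_G(P)/P$. The group $W$ acts cocompactly on $T^P$, and only points of $\Omega_P$ can have nontrivial stabilizer. The nontrivial stabilizers $W_\omega$ thus form a free factor system, and $\overline W$ permutes them. Take the $\overline W$-tree given by Theorem~\ref{t:HK}. If $W_\omega\neq1$, identify $\omega$ with the unique vertex fixed by $W_\omega$. If $W_\omega=1$, the stabilizer of $\omega$ in $\overline W$ is finite and so fixes a vertex. Attach $\omega$ to that vertex by a new edge, and do this equivariantly. We obtain a $\overline W$-tree $Y_P\supset\Omega_P$ in which only points of $\Omega_P$ have nontrivial $W$-stabilizer.

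Use $G_S$ to transport $Y_P$ to the other members of $\calp$, and glue the resulting trees along $\Omega$. The result is a tree because $B$ is a tree. An element of $A$ fixing a point of $Y_P-\Omega_P$ normalizes $P$, and hence lies in $P$. So (2) and (3) hold. All stabilizers in $A$ are proper subgroups, so $A$ has a unique minimal invariant subtree $T_S$. It is cocompact and $G_S$-invariant, and it still satisfies (2) and (3).
\end{proof}

\subsection{Crossing edges}

The group $G$ acts on $Y=\prod_{S\in\cals}T_S$. The midpoint of an edge of $T_S$ divides $Y$ into two sides. Given a vertex $y\in Y$, say that two edges \emph{cross} if each side of one and each side of the other have a point of the orbit $Gy$ in common. Edges of the same tree never cross.

\begin{proposition}\label{p:cross}
There is a vertex $y\in Y$ with the following property. If an edge of $T_S$ crosses an edge of $T_{S'}$, then every vertex of $\lk(S)$ is adjacent to every vertex of $\lk(S')$.
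\end{proposition}

\begin{proof}
For $u\in\G$, let $\Min_S(u)\subset T_S$ be the fixed set or the axis of $u$. These subtrees intersect for commuting elements. Fix a maximal clique $K$ of $\G$. By the Helly property we can choose a vertex $y_S\in\bigcap_{u\in K}\Min_S(u)$ for each $S$. Let $y=(y_S)$.

The conclusion holds if $\lk(S)\subset S'$ or $\lk(S')\subset S$. So suppose that $S\ne S'$ and that neither inclusion holds. We show that no edge of $T_S$ crosses an edge of $T_{S'}$.

The graph $\st(S')-S$ is the join of the nonempty graphs $S'-S$ and $\lk(S')-S$, so it lies in a large component of $\G-S$. Hence $A_{\st(S')}$ fixes a vertex of $T_S$. This is the only point fixed by $A_{S'}$, since $S'\not\subset S$. For an edge $e'$ of $T_{S'}$, let $p(e')\in T_S$ be the unique point fixed by the $A$-stabilizer of $e'$. Define $p(e)\in T_{S'}$ symmetrically for edges $e$ of $T_S$. Let $\Xi\subset T_S\times T_{S'}$ be the $A$-invariant graph consisting of all vertices and all edges of the forms $e\times\{p(e)\}$ and $\{p(e')\}\times e'$.

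For $u\notin S\cap S'$, we claim that
\[ M_u=\Min_S(u)\times\Min_{S'}(u)\subset\Xi. \]
By symmetry, assume $u\notin S$, so that $u$ fixes no edge of $T_S$.
\begin{itemize}
\item Suppose $u\in S'$. Then $u$ fixes a unique point of $T_S$. This point is $p(e')$ for every edge $e'$ fixed by $u$, which proves the claim.
\item Suppose $u\notin S'$. If $u$ is elliptic in both trees, then $M_u$ is a vertex. Otherwise we may assume that $u$ is hyperbolic in $T_S$. Then $\{u\}$ is a component of $\G-S$, so $u$ centralizes $A_S$, and every edge $e$ of its axis has stabilizer $A_S$. As $u\in A_{\st(S)}$, it fixes $p(e)$. It fixes no other point of $T_{S'}$, since $u\notin S'$.
\end{itemize}

The connected sets $M_u$ and $M_w$ meet if $u$ and $w$ are adjacent. By \eqref{e:min}, the union $M=\bigcup_{u\notin S\cap S'}M_u$ is connected. Each generator of $A$ commutes with some $u\notin S\cap S'$, namely itself or a vertex of $\lk(S)$. It then preserves $M_u$. Hence $AM$ is a connected subset of $\Xi$. Moreover $K\not\subset S$, because $K$ is maximal and $\lk(S)\neq\emptyset$. So $(y_S,y_{S'})\in M$.

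Given edges $e\subset T_S$ and $e'\subset T_{S'}$, let $L(e,e')\subset T_S\times T_{S'}$ be the open quadrant formed by the side of $e$ not containing $p(e')$ and the side of $e'$ not containing $p(e)$. The only point of $\Xi$ lying over the midpoint of $e$ has second coordinate $p(e)$, and similarly for $e'$. So $\Xi$ misses the frontier of $L(e,e')$. By minimality $AM$ projects onto $T_S$, so it contains the point of $\Xi$ over the midpoint of $e$. This point is not in $L(e,e')$. By connectedness, $AM$ misses $L(e,e')$.

Thus $y$ lies in none of these quadrants, for any pair $S,S'$ of the kind considered. The group $G$ permutes the quadrants, so all of $Gy$ misses them.
\end{proof}

\subsection{Proof of Theorem~\ref{C}}

We induct on the number of vertices. If $\G$ is complete, then $G$ acts properly and cocompactly by isometries on $\mathbb R^{d(\G)}$, and an equivariant triangulation gives a finite model. Otherwise, take $y$ from Proposition~\ref{p:cross}. Each edge of $\bigsqcup T_S$ partitions $Gy$ into two nonempty sets, and only finitely many edges separate two given points. Let $X$ be the CAT(0) cube complex dual to this space with walls \cite{Ni,Sa}. The walls of a cube cross pairwise, so $\dim X\le|\cals|$. Every finite subgroup of $G$ has a nonempty convex fixed set in $X$. We check the other hypotheses of Lemma~\ref{l:assemble}.

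\smallskip
\textbf{Step 1. Stabilizers.} A vertex of $X$ orients the edges of each $T_S$ consistently. All but finitely many edges point towards $y_S$, so the orientation points to a vertex of $T_S$. This defines an equivariant injection $X^{(0)}\to Y^{(0)}$.

Let $c$ be a $j$-cube, with walls given by edges $e_i\subset T_{S_i}$ for $1\le i\le j$. The subgroup of $A$ fixing every vertex of $c$ is normal of finite index in $G_c$. It is a finite intersection of proper parabolic subgroups, so it is conjugate to some $A_\Lambda$ with $\Lambda\subsetneq\G$. It fixes vertices on both sides of each $e_i$, so it fixes $e_i$, and $\Lambda\subset S_i$.

Choose $x_i\in\lk(S_i)$. These vertices are adjacent to all of $\Lambda$, and they are pairwise adjacent by Proposition~\ref{p:cross}. Hence $d(\Lambda)+j\le d(\G)$. By induction, $G_c$ has a finite model of dimension at most $d(\G)-j$.

\smallskip
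\textbf{Step 2. Cocompactness.} We use the Helly argument of Sageev (see \cite{Sa}). Let $\mathcal C$ be the Cayley graph of $A$. It is the $1$-skeleton of a CAT(0) cube complex in which cosets of special subgroups are convex. The set $Gy$ is a finite union of $A$-orbits. So there is an $A$-equivariant map $h\colon\mathcal C\to Y^{(1)}$, sending edges to finite edge paths, whose image contains $Gy$.

For an edge $e$ of $T_S$, the edges of $\mathcal C$ whose images pass over $e$ form finitely many orbits under the stabilizer $A_e=gA_Sg^{-1}$. They therefore lie in an iterated cubical neighborhood $Z_e$ of $gA_S$. This is a convex subgraph on which $A_e$ acts cocompactly. Choose the $Z_e$ equivariantly under $A$. Then each vertex of $\mathcal C$ lies in only finitely many of them.

Suppose $Z_e\cap Z_{e'}=\emptyset$. Then $h(Z_{e'})$ lies on one side of $e$, and $h(Z_e)$ lies on one side of $e'$. Let $U\subset\mathcal C$ be the preimage of the intersection of the two opposite open sides. Its frontier is empty, and $U\ne\mathcal C$. So $U$ is empty, and $e,e'$ do not cross.

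By the Helly property, the sets $Z_e$ of a pairwise crossing family have a common vertex. There are thus finitely many $A$-orbits of such families. Each maximal cube of $X$ is determined by its family of walls, so $X$ is cocompact.

\smallskip
Lemma~\ref{l:assemble} now gives a finite model of dimension at most $d(\G)$. Equality holds because $G$ contains $\Z^{d(\G)}$. \qed

\section{Restriction homomorphisms}\label{s:res}

Fix sets $\calg$ and $\calh$ of proper special subgroups. Put $O=\out^0(A_\G;\calg\cup\calh)$, and let $\calk$ be the set of all subgraphs preserved by $O$, including $\emptyset$ and $\G$. Then $O=\out^0(A_\G;\calk)$, and $\calk$ is closed under intersection by (R4).

\subsection{Blocks}

Fix a nonempty $\Delta\in\calk$. Let $\calk_\Delta$ be the set of members of $\calk$ properly contained in $\Delta$. Write $Z=Z(\Delta)$ and $\Delta'=\Delta-Z$. By (R1), the restriction of $O$ to $A_\Delta$ lies in $\out^0(A_\Delta;\calk_\Delta)$. So every subgraph preserved by the latter group is in $\calk$. In particular $Z\in\calk$, and $\Theta\cup Z\in\calk$ for all $\Theta\in\calk_\Delta$.

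Call $v\in\Delta$ \emph{new} if it lies in no member of $\calk_\Delta$, and let $D$ be the set of new vertices. Applying (R3) to the graph $\Delta$ gives
\begin{equation}\label{e:new}
\lk(v)\cap\Delta\subset\st(w)\qquad\text{for all } v\in D \text{ and } w\in\Delta.
\end{equation}

If $\Delta$ is not complete, a \emph{block} is a component of $\Delta'$ under $\calk_\Delta$-adjacency. In this case $Z\in\calk_\Delta$ and $|\Delta'|\ge2$. By \eqref{e:new}, each new vertex is isolated in $\Delta'$ and forms a block by itself.

\begin{lemma}\label{l:blocks}
Suppose that $\Delta'$ is disconnected.
\begin{enumerate}
\item If there are at least two blocks, then $Z\cup K\in\calk_\Delta$ for each block $K$ that is not a new vertex.
\item If there is one block, then $\Delta$ is a union of two members of $\calk_\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be a block that is not a new vertex. If $K=\Delta'$, assume that the conclusion of (2) fails. Then no two members of $\calk_\Delta$ contained in $Z\cup K$ have union $\Delta$. It suffices to prove that $Z\cup K\in\calk_\Delta$, since this is absurd when $K=\Delta'$.

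If $\Theta\in\calk_\Delta$ meets $K$, then $\Theta\cup Z\subset Z\cup K$, and so $\Theta\cup Z\in\calk_\Delta$. We may therefore choose $M\in\calk_\Delta$ maximal subject to $Z\subsetneq M\subset Z\cup K$.

Let $C$ be a component of $\Delta'$ that meets $M$ and has at least two vertices. Then $Z\cup C\in\calk_\Delta$ by Lemma~\ref{l:sep}. By (R4), applied in $\Delta$, we have $M\cup C\in\calk_\Delta$, so $C\subset M$. Thus $M$ contains the star in $\Delta$ of each vertex of $M-Z$. Now let $\Theta\in\calk_\Delta$ meet $M-Z$. By (R4) again, $M\cup\Theta\in\calk_\Delta$, so $\Theta\subset M$. Hence $M-Z$ is the whole block $K$.
\end{proof}

Call $\Delta$ \emph{principal} if it is complete, or has a new vertex, or has at least three blocks. Otherwise call it \emph{secondary}.

\subsection{Principal subgraphs}

To a principal $\Delta$ we attach a quotient $\overline A_\Delta$ of $A_\Delta$ and a subgroup $P_\Delta\le\out(\overline A_\Delta)$.
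\begin{itemize}
\item If $\Delta$ is complete, let $\overline A_\Delta=A_\Delta/A_{\Delta-D}\cong\Z^D$ and $P_\Delta=\gl(\overline A_\Delta)$.
\item Otherwise there are at least two blocks. Let $K_1,\dots,K_k$ be those that are not new vertices, and let $m=|D|$. Put
\[ \overline A_\Delta=A_\Delta/A_Z=A_{K_1}*\dots*A_{K_k}*\F_m, \]
and let $P_\Delta$ be the Fouxe-Rabinovitch group $\out(\overline A_\Delta;\{A_{K_i}\}^t)$.
\end{itemize}
The group $O$ acts on $\overline A_\Delta$ by outer automorphisms. By Lemma~\ref{l:blocks}, an element that acts trivially on all members of $\calk_\Delta$ induces an element of $P_\Delta$. The converse holds in a strong form.

\begin{proposition}\label{p:lift}
Let $\Delta$ be principal. Every element of $P_\Delta$ is induced by an element of $O$ that acts trivially on every member of $\caln=\{\Theta\in\calk:\Delta\not\subset\Theta\}$.
\end{proposition}

\begin{proof}
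We first find generators. If $\Delta$ is complete, then $P_\Delta$ is generated by inversions and transvections moving a new vertex. Otherwise, apply Lemma~\ref{l:sigma} to $\Delta'$ and the singletons in $\Delta'-D$. The resulting graph symmetry only permutes isolated vertices, so $P_\Delta\le\out^0(A_{\Delta'})$. By (R1) and (R2), $P_\Delta$ is generated by inversions and transvections moving a new vertex, together with the $\pi^x_K$ for which $K$ is a block and $x\in\Delta'-K$. If there are only two blocks, one is a new vertex $v$. Then $\pi^x_K$ is either inner or a product of inversions and transvections moving $v$, so it is not needed.

If $\Theta\in\caln$, then $\Theta\cap\Delta\in\calk_\Delta$. So $\Theta$ contains no new vertex and meets at most one block.

\smallskip
\textbf{Step 1. Inversions and transvections.} Let $v\in D$ and $w\in\Delta$. If $t\in\lk(v)-\Delta$, then $\lk(t)\cap\Delta\in\calk$ by (R5). This set contains $v$, so it equals $\Delta$, and $t\in\lk(w)$. With \eqref{e:new}, this shows that $v\le w$ in $\G$. Hence the inversions and transvections above are defined on $A_\G$. They fix each member of $\caln$ pointwise and preserve each subgraph containing $\Delta$.

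\smallskip
\textbf{Step 2. Partial conjugations.} Suppose there are at least three blocks. Let $K$ be a block and let $x\in\Delta'-K$. Let $L$ be the set of vertices joined to $K$ by an $\caln$-path in $\G-\st(x)$. By (R2), $\pi^x_L$ acts trivially on each member of $\caln$ and preserves each subgraph containing $\Delta$. It remains to show that $L\cap\Delta=K$.

If not, there is an $\caln$-path $t_0,\dots,t_{r+1}$ in $\G-\st(x)$ whose endpoints lie in different blocks and whose other vertices lie outside $\Delta$. Necessarily $r\ge1$. Let $\Theta_i=\emptyset$ if $t_i$ and $t_{i+1}$ are adjacent, and otherwise choose $\Theta_i\in\caln$ containing both. Consider the sequence
\[ \Theta_0\cap\Delta,\quad \lk(t_1)\cap\Delta,\quad \Theta_1\cap\Delta,\quad\dots,\quad \lk(t_r)\cap\Delta,\quad \Theta_r\cap\Delta . \]
Every term is in $\calk_\Delta$. For the links, this follows from (R5) and the fact that they omit $x$. So each term meets at most one block. The union of the terms contains $t_0$ and $t_{r+1}$. There is therefore a run of consecutive terms whose union $\Lambda$ meets exactly two blocks.

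Let $T$ be the set of $t_i$ whose links occur in this run, and let $\caln'$ be the set of $\Theta_i$ that occur in it. Then $T$ is nonempty and $\caln'$-connected, and $\Lambda$ is the set of vertices of $\Delta$ that are $\caln'$-adjacent to a vertex of $T$. So $\Lambda\in\calk$ by (R5). As there is a third block, $\Lambda\in\calk_\Delta$. But a member of $\calk_\Delta$ cannot meet two blocks.
\end{proof}

\subsection{Secondary subgraphs}

\begin{lemma}\label{l:secondary}
Let $\Delta$ be secondary, and let $O_\Delta\le\out(A_\Delta)$ be the restriction of the group of elements of $O$ that act trivially on all members of $\calk_\Delta$. Then one of the following holds.
\begin{enumerate}
\item $O_\Delta$ is finitely generated and free abelian.
\item $O_\Delta$ lies in a subgroup of $\out(A_\Delta)$ that is a RAAG, in which each nontrivial elementary automorphism is a standard generator or the inverse of one.
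\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\Delta'$ is connected. There are no new vertices, so $O_\Delta$ acts trivially on $H_1(A_\Delta)$. The kernel of $\out(A_\Delta)\to\out(A_{\Delta'})$ acts faithfully on $H_1(A_\Delta)$, so $O_\Delta$ embeds in $\out^0(A_{\Delta'})$. If $\Theta\subsetneq\Delta'$ is preserved by $\out^0(A_{\Delta'})$, then $\Theta\cup Z\in\calk_\Delta$, so the image of $O_\Delta$ acts trivially on $\Theta$. Now (R6) gives (1).

Otherwise Lemma~\ref{l:blocks} gives $\Delta=M_1\cup M_2$ with $M_1,M_2\in\calk_\Delta$. Thus $O_\Delta$ lies in $J=\out^0(A_\Delta;\{M_1,M_2\}^t)$. Write $\varphi_a$ for the automorphism, if it exists, that is the identity on $M_1$ and conjugation by $a$ on $M_2$. The group $J$ contains no inversions or transvections. By (R2), each extended partial conjugation in $J$ is trivial or is the class of some $\varphi_x^{\pm1}$ with $x\in\Delta$. If $x$ centralizes $A_{M_1}$ or $A_{M_2}$, then $\varphi_x$ is inner.

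Let $U$ be the set of vertices $x\in\Delta$ that centralize neither subgroup and for which $\varphi_x$ exists. Put $U_1=U\cap M_1$ and $U_2=U-M_1$. One has
\[ \varphi_a\varphi_x^{\pm1}=\varphi_{x^{\pm1}a}\quad(x\in U_1),\qquad \varphi_a\varphi_x^{\pm1}=\varphi_{ax^{\pm1}}\quad(x\in U_2). \]
So $(g,h)\mapsto\varphi_{g^{-1}h}$ defines a homomorphism $A_{U_1}\times A_{U_2}\to J$, which is onto by (R1).

If $\varphi_{g^{-1}h}$ is inner, then $g^{-1}h$ lies in the product of the centralizers of $A_{M_1}$ and $A_{M_2}$. These are special subgroups on vertices outside $U$. Retracting onto $A_U$ gives $g^{-1}h=1$, and so $g=h=1$. Hence $J\cong A_{U_1}\times A_{U_2}$, and (2) holds.
\end{proof}

Restrictions to different secondary subgraphs need not be independent. Their joint image is nevertheless well behaved.

\begin{proposition}\label{p:subdirect}
Let $\Delta_1,\dots,\Delta_r\in\calk$ be secondary. Let $N=\out^0(A_\G;\calg,\caln^t)$, where $\caln\subset\calk$ contains $\calh$ and every $\calk_{\Delta_i}$. Let $Q$ be the image of $N$ in $\prod_i\out(A_{\Delta_i})$. Then the center $Z(Q)$ is finitely generated and free abelian, and $Q/Z(Q)$ is a RAAG.
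\end{proposition}

\begin{proof}
Let $Q_i$ be the projection of $Q$ to the $i$th factor. Let $Q^{(i)}\lhd Q$ consist of the elements whose first $i-1$ coordinates are trivial, and let $Q_i'\lhd Q_i$ be its projection. Both $Q$ and $Q^{(i)}$ are images of relative automorphism groups, to which (R1) applies. By Lemma~\ref{l:secondary}, either $Q_i$ is finitely generated and free abelian, or $Q_i$ is a RAAG and $Q_i'$ is a special subgroup of it. In the second case $Q'_i$ is a direct factor of $Q_i$, by the formula for normalizers. In both cases $Q_i'=Z(Q_i')\times B_i$, where $B_i$ is a possibly trivial RAAG with trivial center, and there is a retraction $Q_i\to B_i$.

Combine these retractions into a map $q\colon Q\to\prod_iB_i$. Elements of $Q^{(i)}$ realize any value in the $i$th coordinate while being trivial in all earlier ones. So $q$ is onto. If $H=\ker q$, then $(H\cap Q^{(i)})/(H\cap Q^{(i+1)})$ embeds in $Z(Q_i')$. Hence $H$ is solvable.

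Two noncommuting elements of a RAAG generate a free group \cite{Ba}, so every solvable normal subgroup of a RAAG is central. Therefore $H\le\prod_iZ(Q_i)$, and $H$ is central, finitely generated and free abelian. As $\prod_iB_i$ has trivial center, $H=Z(Q)$.
\end{proof}

\section{Decomposing $\out(A_\G)$}\label{s:dec}

Keep the notation of Section~\ref{s:res}, and let $R=\out(A_\G;\calg,\calh^t)$.

\subsection{The normal series}

By Lemma~\ref{l:sigma}, each $\Phi\in R$ equals $\sigma\Phi_0$, where $\Phi_0\in O$ and $\sigma$ is a graph symmetry stabilizing each member of $\calg\cup\calh$. Such a $\sigma$ normalizes $O$. It therefore permutes $\calk$, respecting new vertices and blocks. So $R$ acts on $\calk$, and $\Phi$ induces an isomorphism $A_\Delta\to A_{\sigma(\Delta)}$ for each $\Delta\in\calk$. This isomorphism is well defined up to inner automorphisms, by the formula for normalizers. If $\Delta$ is principal, it descends to an isomorphism $\overline A_\Delta\to\overline A_{\sigma(\Delta)}$. When $\Delta$ is not complete, this map respects the free factor systems, by Lemma~\ref{l:blocks}.

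\begin{proof}[Proof of Theorem~\ref{D}]
Let $N_j$ consist of the elements of $R\cap\out^0(A_\G)$ that act trivially on every member of $\calk$ with at most $j$ vertices. These subgroups lie in $O$ and are normal in $R$. The quotient $R/N_0$ is finite, and $N_{|\G|}=1$.

Fix $j\ge1$. Let $I_j$ be the set of principal members of $\calk$ that have $j$ vertices and lie in no member of $\calh$. This set is $R$-invariant. Define
\[ N_j'=\ker\Big(N_{j-1}\to\prod_{\Delta\in I_j}P_\Delta\Big),\qquad N_j''=\ker\Big(N_{j-1}\to\prod_{\Delta\in I_j}\out(A_\Delta)\Big). \]
Then $N_{j-1}\ge N_j'\ge N_j''\ge N_j$, and all four groups are normal in $R$. We identify the quotients.

For $\Delta\in I_j$, the lifts in Proposition~\ref{p:lift} act trivially on the members of $\calh$, on all smaller members of $\calk$, and on all other members with $j$ vertices. Hence
\begin{equation}\label{e:prod}
N_{j-1}/N_j'\cong\prod_{\Delta\in I_j}P_\Delta .
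\end{equation}

For $\Delta\in I_j$, let $C_\Delta$ be the kernel of $A_\Delta\to\overline A_\Delta$. It is a central special subgroup. An element of $N_j'$ restricts to the identity on $C_\Delta$ and is inner on $\overline A_\Delta$. So $N_j'/N_j''$ embeds in $\prod_{\Delta\in I_j}\Hom(\overline A_\Delta,C_\Delta)$. It is thus finitely generated and free abelian, and in particular a RAAG.

Finally, $N_j''$ acts trivially on every principal member of $\calk$ with $j$ vertices. So $N_j''/N_j$ is its image under restriction to the secondary ones, and Proposition~\ref{p:subdirect} applies. Insert the preimage of the center of $N_j''/N_j$ into the series. It is normal in $R$, and the two resulting quotients are RAAGs.
\end{proof}

\subsection{Building blocks}

For each principal $\Delta$ we recall a simplicial complex $X_\Delta$ and an integer $\delta_\Delta$. The complex depends naturally on $\overline A_\Delta$, together with its free factor system when $\Delta$ is not complete. It has the following properties.
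\begin{enumerate}
\item[(X1)] $P_\Delta$ acts cocompactly on $X_\Delta$.
\item[(X2)] Each finite subgroup of $\out(\overline A_\Delta)$ that preserves the free factor system, if there is one, has contractible fixed set.
\item[(X3)] The stabilizer in $P_\Delta$ of each simplex $c$ has a naturally defined finite index subgroup $\Tw(c)$. It is a RAAG of cohomological dimension at most $\delta_\Delta-\dim c$.
\item[(X4)] $P_\Delta$ contains a finitely generated torsion-free nilpotent subgroup of Hirsch length $\delta_\Delta$.
\end{enumerate}

Suppose that $\Delta$ is complete and $m=|D|$. Let $X_\Delta$ be Ash's well-rounded retract \cite{Ash}, triangulated equivariantly, or a point if $m\le1$. It is a cocompact equivariant deformation retract of the symmetric space, of dimension $\delta_\Delta=m(m-1)/2$. Take $\Tw(c)=1$, and use the unitriangular matrices for (X4).

Otherwise $\overline A_\Delta=A_{K_1}*\dots*A_{K_k}*\F_m$. Let $X_\Delta$ be the spine of the Outer space of this free product \cite{CuV,GL1}. Its vertices are the minimal trees with trivial edge stabilizers whose nontrivial vertex stabilizers are the conjugates of the $A_{K_i}$. Its simplices are the chains of collapses $T_0\to\dots\to T_s$. Property (X1) is in \cite{GL1}. The fixed set in (X2) is nonempty by Theorem~\ref{t:HK}. Guirardel and Levitt show that a nonempty fixed set in the Outer space is contractible \cite[Section 8]{GL2}, and the spine is an equivariant deformation retract. This gives (X2), which is used in the same way in \cite{DS}.

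If $k=0$, take $\Tw(c)=1$ and $\delta_\Delta=2m-3$. This is both the dimension of the spine and the rank of a free abelian subgroup of $\out(\F_m)$ \cite{CuV}.

If $k\ge1$, we repeat the count in \cite{DSW}. Put $d_i=d(K_i)$ and $z_i=|Z(K_i)|$, and let
\[ \delta_\Delta=(2m+k-2)\max_i d_i+\sum_i(d_i-z_i). \]
For $c=(T_0\to\dots\to T_s)$, let $\Tw(c)$ consist of the elements of $P_\Delta$ that fix $T_0$ and act trivially on its quotient graph. These elements fix $c$. If the vertex labeled $A_{K_i}$ has valence $n_i$ in the quotient graph, then
\[ \Tw(c)\cong\prod_i A_{K_i}^{\,n_i}/Z(A_{K_i}), \]
where each center is embedded diagonally (\cite{Le}, \cite[Section 5]{GL1}). This is a RAAG of cohomological dimension $\sum_i(n_id_i-z_i)$.

Let $f$ be the number of unlabeled vertices of the quotient graph. Each collapse reduces this number, so $s\le f$. Unlabeled vertices have valence at least three and the graph has rank $m$, so $f+\sum_i(n_i-1)\le2m+k-2$. Therefore
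\[ s+\sum_i(n_id_i-z_i)\le f+\sum_i(n_i-1)d_i+\sum_i(d_i-z_i)\le\delta_\Delta, \]
which is (X3). For (X4), take the graph in which $m$ loops and $k-1$ other edges are attached to a vertex with $d_i$ maximal. Its group $\Tw(c)$ contains $\Z^{\delta_\Delta}$.

\begin{lemma}\label{l:product}
Let $\overline Q\le R/N_j'$ contain $N_{j-1}/N_j'$ with finite index. Then $\overline Q$ has a finite model of dimension at most $\sum_{\Delta\in I_j}\delta_\Delta$.
\end{lemma}

\begin{proof}
The group $R/N_j'$ acts on $X=\prod_{\Delta\in I_j}X_\Delta$, possibly permuting the factors. The action of $\overline Q$ is cocompact by \eqref{e:prod} and (X1). Let $F\le\overline Q$ be finite, and let $F_\Delta$ be the stabilizer in $F$ of $\Delta\in I_j$. Then $X^F$ is homeomorphic to the product of the sets $X_\Delta^{F_\Delta}$, with one $\Delta$ from each $F$-orbit. It is contractible by (X2).

By \eqref{e:prod} and (X3), the stabilizer of a cell $c=\prod c_\Delta$ contains the RAAG $\prod\Tw(c_\Delta)$ as a normal subgroup of finite index. By Theorem~\ref{C}, it has a finite model of dimension at most $\sum\delta_\Delta-\dim c$. Apply Lemma~\ref{l:assemble}.
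\end{proof}

\subsection{Proof of Theorem~\ref{A}}

Let $1=L_0\le\dots\le L_n=R$ be the normal series constructed above. For $\aut(A_\G)$, take the preimage of the series for $\out(A_\G)$ and add the trivial group at the bottom. The extra quotient is the group of inner automorphisms, which is the RAAG $A_{\G-Z(\G)}$.

Assign to $L_i/L_{i-1}$ a number $\ell_i$, as follows. It is $0$ for the finite quotient, $d(\Lambda)$ for a RAAG $A_\Lambda$, and $\sum\delta_\Delta$ for a product as in \eqref{e:prod}. By Theorem~\ref{C} and Lemma~\ref{l:product}, every subgroup of $R/L_{i-1}$ containing $L_i/L_{i-1}$ with finite index has a finite model of dimension at most $\ell_i$.

The cell stabilizers for the action of $R/L_{i-1}$ on a finite model for $R/L_i$ are subgroups of this kind. Finite subgroups have contractible fixed sets in this action. So Lemma~\ref{l:assemble} and downward induction give a finite model for each $R/L_{i-1}$, of dimension at most $\ell_i+\dots+\ell_n$. In particular, $R$ has a finite model $X$ with $\dim X\le\sum_i\ell_i$.

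For the lower bound we use rational cohomological dimension, as in \cite{DSW}. A group with a finite model is of type FP over $\Q$, and its dimension $\cd_\Q$ is at most that of the model. The group $L_i/L_{i-1}$ contains a finitely generated torsion-free nilpotent subgroup of Hirsch length $\ell_i$, by (X4) or by taking a clique. Hence $\cd_\Q(L_i/L_{i-1})=\ell_i$.

Fel'dman's theorem \cite[Theorem 5.5]{Bi} states that $\cd_\Q G=\cd_\Q N+\cd_\Q(G/N)$ whenever $N\lhd G$ is of type FP over $\Q$ and $\cd_\Q(G/N)$ is finite. So $\cd_\Q R=\sum_i\ell_i$. The group $R$ is virtually torsion-free \cite[Section 4.3]{DW}, and therefore
\[ \sum_i\ell_i=\cd_\Q R\le\vcd(R)\le\dim X\le\sum_i\ell_i. \]
Thus $\dim X=\vcd(R)$. \qed

\section{Consequences and an example}

\begin{proof}[Proof of Corollary~\ref{B}]
Let $X$ be the model from Theorem~\ref{A}. Every finite subgroup $F$ fixes a vertex. There are finitely many orbits of vertices and their stabilizers are finite, which gives (1).

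For the same reason, the $F$-fixed cells in each $R$-orbit form finitely many orbits under the normalizer of $F$. So the normalizer acts properly and cocompactly on the contractible complex $X^F$. It is virtually torsion-free and contains the centralizer with finite index, which gives (2).

A torsion-free finite index subgroup acts freely and cocompactly on $X$, which gives (3).
\end{proof}

As an example, take a path with four vertices, and replace its vertex groups in order by $\F_p$, $\Z^q$, $\Z^r$ and $\F_s$. Day and Wade compute the vcd of $\out(A_\G)$ for this graph in \cite[Section 6.3]{DW}. By Theorem~\ref{A}, the full group has a finite model of dimension
\[ \frac{q(q-1)}2+\frac{r(r-1)}2+rs+pq+q(2s-1)+r(2p-1). \]
If $q\ge2$, the group contains twisted torsion coming from $\gl(q,\Z)$. If $(p,q)=(s,r)$, it contains a graph symmetry reversing the path. These are the two kinds of finite subgroup left aside in \cite{BCV2}.

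\end{document}
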